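# The Hodge conjecture for O'Grady tenfolds without real multiplication

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Hodge conjecture for every projective hyper-Kähler manifold of OG10 type whose transcendental Hodge structure has no real multiplication. This includes all those of Picard rank one. We also prove that every rational Hodge isometry between the second cohomology groups of projective manifolds of OG10 type is algebraic, and we compute their homological motives in terms of $H^2$. The key is a new algebraic cycle. We find it on O'Grady's moduli space of sheaves and carry it to all projective deformations by a derived equivalence and semiregularity.

## 1. Introduction

An *O'Grady tenfold* will mean a complex projective hyper-Kähler manifold of OG10 type. Cohomology, Néron–Severi groups and cycles have rational coefficients. A linear map between cohomology groups is *algebraic* if it is induced by an algebraic cycle.

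### Previous results

Felisetti, Giovenzana and Grossi [FGG] characterise the O'Grady tenfolds that are birational to resolved moduli spaces of (twisted) sheaves on a K3 surface. These have Picard rank $\rho\ge3$. Floccari, Fu and Zhang [FFZ] control the motives of such moduli spaces, and of their analogues attached to cubic fourfolds ($\rho\geq 2$), by the motive of the surface or the cubic. This gives the Hodge conjecture for special members of the deformation class. They also prove that every O'Grady tenfold has abelian André motive and satisfies the Mumford–Tate conjecture.

The strongest general result on algebraic cycles is due to Hartlieb and Shah [HS]. They prove the Lefschetz standard conjecture for all O'Grady tenfolds, using Fourier–Mukai kernels that also realise certain Hodge isometries.

For other deformation types, all rational Hodge isometries are algebraic for K3 surfaces [Bu, H2] and for $K3^{[n]}$ type [M2]. The Hodge conjecture was recently proved for generalised Kummer type [FF, WW]. To our knowledge, it was not known for any O'Grady tenfold of Picard rank one.

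### New results

Let $T(X)\subset H^2(X)$ be the transcendental part, and put $K=\operatorname{End}_{\rm Hdg}T(X)$. By Zarhin [Z], $K$ is a totally real field or a CM field. We say that $X$ has *real multiplication* if $K$ is totally real and $K\ne\mathbb Q$.

**Theorem A.** *Let $X$ be an O'Grady tenfold.*

1. *If $X$ has no real multiplication, the Hodge conjecture holds for $X$. This applies whenever $\rho(X)\in\{1,5,7,11,13,17\}$ or $\rho(X)\ge19$.*
2. *If $K$ is a CM field, it holds for all powers of $X$. If $K=\mathbb Q$, it holds for $X^k$ when $2k<\dim T(X)$.*
3. *In all cases, the following are equivalent: the Hodge conjecture for $X$; the Hodge conjecture for $H^4(X)$; the algebraicity of all elements of $K$.*

**Theorem B.** *Every Hodge isometry $H^2(X)\to H^2(X')$ between O'Grady tenfolds is algebraic. It extends to an algebraic isomorphism of graded rings $H^*(X)\to H^*(X')$.*

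**Theorem C.** *For an O'Grady tenfold $X$, put $\widetilde{\mathfrak h}=\mathbf 1\oplus\mathfrak h^2(X)\oplus\mathbf 1(-2)$. There is an isomorphism of homological motives*
$$\mathfrak h(X)\cong \mathbb S_{[5]}(\widetilde{\mathfrak h})\oplus\mathbb S_{[2,2]}(\widetilde{\mathfrak h})(-1).$$
*Here $\mathbb S_{[\lambda]}$ is the traceless part of the Schur functor, for the quadratic form of §2.1.*

We also obtain a motivic counterpart of the criterion of [FGG].

**Corollary D.** *Suppose that $T(X)$ embeds isometrically in the rational K3 lattice, as it does whenever $\rho(X)\ge5$. Then $\mathfrak h(X)$ is isomorphic, as an algebra, to the motive of O'Grady's resolved moduli space of sheaves on a projective K3 surface $S$. The Hodge conjecture holds for $X$ if and only if it holds for $S\times S$.*

We do not settle the case of real multiplication. In each 21-dimensional polarised moduli space, it occurs on a countable union of subvarieties of dimension at most 9. By Corollary D, it contains the Hodge conjecture for squares of K3 surfaces. (A proof of the latter was announced in [OA], together with a Kuga–Satake manuscript that has since been withdrawn. We use neither.)

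### The obstacle and the method

One has $H^*(X)=A\oplus R$, where $A$ is the subring generated by $H^2$. The summand $R$ always contains nonzero Hodge classes, starting in degree 6. Derived equivalences preserve this decomposition, so their action does not produce classes in $R$ from classes in $A$.

In §5 we find a smooth Lagrangian subvariety of the square of O'Grady's tenfold whose class does not preserve $A$. It lies over the most singular stratum of the moduli space, and line bundles on it are semiregular. After conjugation by a derived equivalence, its class stays of Hodge type under all deformations. Semiregularity then shows that it stays algebraic.

The idea of applying a derived equivalence before a semiregularity argument comes from Markman [M3]. The reduction of isometries to reflections follows Buskin [Bu]. The group argument in §6 is modelled on the defect group of [FFZ]. We rely on two recent preprints, [HS] and [P], whose results are stated below.

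## 2. Background

### 2.1. Cohomology

Write $V=V_X=H^2(X)$, with Beauville–Bogomolov form $(\ ,\ )$, and put $q(y)=(y,y)$. By Rapagnetta [R], the integral lattice is $\Lambda=U^3\oplus E_8(-1)^2\oplus A_2(-1)$, and $\int y^{10}=945\,q(y)^5$. Equivalently,
$$\int_X y_1\cdots y_{10}=\sum_{\text{pairings of }\{1,\dots,10\}}\ \prod_{\{i,j\}}(y_i,y_j).\tag{1}$$

Put $\widetilde V=\mathbb Q\alpha\oplus V\oplus\mathbb Q\beta$, where $\alpha,\beta$ are isotropic, orthogonal to $V$, and satisfy $(\alpha,\beta)=-1$. Let $e_\lambda$ be cup product with $\lambda\in V$. When $q(\lambda)\neq0$, let $f_\lambda$ be the dual Lefschetz operator. These operators generate the Looijenga–Lunts–Verbitsky algebra, which is $\mathfrak{so}(\widetilde V)$; see [GKLR, T].

In $\mathfrak{so}(\widetilde V)=\bigwedge^2\widetilde V$, the operators $e_\lambda$ and $f_\lambda$ are nonzero multiples of $\lambda\wedge\beta$ and $\lambda\wedge\alpha$. We write $\exp(\lambda)$ for $\exp(e_\lambda)$. On $\widetilde V$ it acts by
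$$\alpha\mapsto\alpha+\lambda+\tfrac12q(\lambda)\beta,\qquad \mu\mapsto\mu+(\lambda,\mu)\beta\quad(\mu\in V),\qquad\beta\mapsto\beta .$$
The subalgebra $\mathfrak{so}(V)$ acts on $H^*(X)$ by derivations. Its complexification contains the operator acting by $p-q$ on $H^{p,q}$.

By [dCRS, GKLR], the odd cohomology vanishes and there is an isomorphism of $\mathfrak{so}(\widetilde V)$-modules
$$\tau\colon H^*(X)=A\oplus R\xrightarrow{\ \sim\ }\mathbb S_{[5]}\widetilde V\oplus\mathbb S_{[2,2]}\widetilde V .\tag{2}$$
The two summands are absolutely irreducible, of different dimensions. The groups $H^0,H^2,H^{18},H^{20}$ correspond to $\mathbb Q\alpha^5,\alpha^4V,\beta^4V,\mathbb Q\beta^5$. Through (2), an isometry $\gamma\colon\widetilde V_X\to\widetilde V_Y$ induces a map $\mathbb S(\gamma)\colon H^*(X)\to H^*(Y)$.

We say that an isomorphism $\Psi\colon H^*(X)\to H^*(Y)$ *covers* $\gamma$ if $\Psi\xi\Psi^{-1}$ is the action of $\gamma\xi\gamma^{-1}$ for every $\xi\in\mathfrak{so}(\widetilde V_X)$. It then also covers $-\gamma$. By Schur's lemma, $\Psi$ respects (2) and is a nonzero multiple of $\mathbb S(\gamma)$ on each summand.

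Taelman [T] shows that, for an equivalence $\Phi\colon D^b(X)\to D^b(Y)$ of O'Grady tenfolds, the cohomological transform $\Phi^H$ covers a Hodge isometry $\widetilde\Phi$.

### 2.2. The group fixing algebraic classes

Let $\mathsf G\subset GL(H^*(X))$ be the algebraic group fixing all algebraic classes on all powers of $X$.

**Lemma 2.1.** *A class in $H^*(X^k)$ is algebraic if and only if it is $\mathsf G$-invariant. The group $\mathsf G$ acts by graded ring automorphisms, commutes with algebraic endomorphisms, and acts on $V$ by isometries.*

*Proof.* The Lefschetz standard conjecture holds for $X$ [HS, Theorem 6.1]. So the Künneth projectors are algebraic, and the homological motives generated by $X$ form a semisimple Tannakian category [An, §4]. Consider the kernel of the Tate character in its Tannaka group. Its invariants in $H^*(X^k)$ are exactly the algebraic classes, and it is contained in $\mathsf G$. This proves the first statement.

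The group $\mathsf G$ fixes the diagonal, so it preserves the Poincaré pairing and commutes with algebraic correspondences. Applied to the Künneth projectors and the small diagonal, this shows that it acts by graded ring automorphisms. It therefore preserves $q^5$. Since it fixes an ample class, it preserves $q$. ∎

In particular, the isomorphism $H^{18}(X)=V^\vee\to V$ defined by $q$ is algebraic.

### 2.3. Periods

Fix a connected component $\mathfrak M$ of the moduli space of $\Lambda$-marked manifolds of OG10 type. Every manifold of this type has a marking in $\mathfrak M$. We view periods as oriented positive planes in $\Lambda_{\mathbb R}$. For $N\subset\Lambda_{\mathbb Q}$, let $D_N$ be the set of periods orthogonal to $N$. If $N$ contains a positive vector, all manifolds with period in $D_N$ are projective.

There is a constant $C$ such that all primitive wall classes satisfy $-C\le q(\delta)<0$ [MO]. Call any $\delta\in\Lambda$ satisfying these inequalities *short*. We use three standard facts.

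**(P1)** Only finitely many short vectors are orthogonal to some member of a given compact family of positive three-spaces. This holds because the orthogonal complements are negative definite.

**(P2)** The period map on $\mathfrak M$ is surjective. Its fibre over $x$ is a single point if $x^\perp\cap\Lambda$ contains no negative vector. Suppose $I\subset x^\perp$ is a connected set of positive vectors, none orthogonal to a short vector of $x^\perp$. Then some $X\in\mathfrak M$ with period $x$ has $I$ or $-I$ in its Kähler cone. See [M1, Theorems 2.2 and 5.16] and [AV].

**(P3)** Consider a smooth proper family of compact Kähler manifolds over a ball, and a flat rational class. The locus where this class is a combination of analytic cycles is either meagre or the whole ball. Indeed, volumes on each component of the relative cycle space are locally bounded over the base. The components are therefore proper [Fu], and the locus is a countable union of closed analytic subsets.

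### 2.4. Derived equivalences

We use the following result [HS, Theorem 1.3, §2.2 and Corollary 5.9].

**Theorem (Hartlieb–Shah).** *There are $\phi\in O(\Lambda_{\mathbb Q})$ and $b,b'\in\Lambda_{\mathbb Q}$ with the following property. For every projective $X\in\mathfrak M$ with period $x$, there is a marked O'Grady tenfold $Y$ with period $\phi x$ and an equivalence $D^b(X,[b])\cong D^b(Y,[b'])$ whose kernel is a twisted vector bundle.*

Here $[b]$ and $[b']$ are the Brauer classes defined by the B-fields $b$ and $b'$.

Call $X$ *admissible* if there is an untwisted equivalence $\Phi\colon D^b(X)\to D^b(Y)$, with $Y$ an O'Grady tenfold, whose kernel has nonzero rank.

**Lemma 2.2.** *Let $N\subset\Lambda_{\mathbb Q}$ be nondegenerate of signature $(1,1)$ or $(1,2)$. For a dense set of $x\in D_N$, every $X\in\mathfrak M$ with period $x$ is admissible.*

*Proof.* Both Brauer classes vanish if $x$ is orthogonal to some $\lambda_1\in b+\Lambda$ and some $\lambda_2\in\phi^{-1}(b'+\Lambda)$.

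Given $x_0\in D_N$, choose orthogonal negative real vectors $u_1,u_2\in N^\perp\cap x_0^\perp$. As $t\to\infty$, choose $\lambda_i(t)$ in these cosets at bounded distance from $tu_i$. The subspace $N_{\mathbb R}+\mathbb R\lambda_1(t)+\mathbb R\lambda_2(t)$ converges to the nondegenerate subspace $N_{\mathbb R}+\mathbb Ru_1+\mathbb Ru_2\subset x_0^\perp$. Projecting $x_0$ to its orthogonal complement gives suitable periods converging to $x_0$. ∎

Suppose the kernel of $\Phi$ has nonzero rank. The class $\Phi^H(\mathrm{pt})$ is proportional to $(\widetilde\Phi\beta)^5$, so $(\widetilde\Phi\beta,\beta)\ne0$. An isotropic rational Hodge vector not orthogonal to $\beta$ is proportional to $\exp(\lambda)\alpha$ for some $\lambda\in \mathrm{NS}$. Applying this to $\widetilde\Phi\beta$ and $\widetilde\Phi^{-1}\beta$ gives, as in [M2],
$$\widetilde\Phi=\exp(B')\,\gamma_0\exp(B),\qquad B\in \mathrm{NS}(X),\quad B'\in \mathrm{NS}(Y).\tag{3}$$
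Here $\gamma_0$ exchanges the lines $\mathbb Q\alpha$ and $\mathbb Q\beta$, and restricts to a Hodge isometry $V_X\to V_Y$.

## 3. Semiregular kernels

A perfect complex $\mathcal E$ on a smooth projective variety $W$ is *semiregular* if the semiregularity map $\operatorname{Ext}^2(\mathcal E,\mathcal E)\to HH_{-2}(W)$ is injective. This property is invariant under Fourier–Mukai equivalences [P, §2]. The following theorem builds on work of Buchweitz–Flenner and Pridham.

**Theorem (Perry [P, Theorem 1.1]).** *Let $\mathcal W\to\mathcal B$ be a smooth proper family of complex varieties. Let $\mathcal E$ be a semiregular perfect complex on a fibre $W$, with $\operatorname{Ext}^{<0}(\mathcal E,\mathcal E)=0$, and let $B\in \mathrm{NS}(W)$. If $\exp(B)\operatorname{ch}(\mathcal E)$ extends to a global flat section of Hodge classes, then this section is algebraic on every fibre.*

The next lemma is in the spirit of Voisin's theorem on deformations of Lagrangians [V]. We write $v(\mathcal E)=\operatorname{ch}(\mathcal E)\sqrt{\operatorname{td}_W}$.

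**Lemma 3.1.** *Let $(W,\omega)$ be a smooth projective holomorphic symplectic variety of dimension $2n\ge4$. Let $i\colon Z\hookrightarrow W$ be a smooth connected Lagrangian such that $H^2(W)\to H^2(Z)$ is surjective. Then $\mathcal E=i_*\mathcal L$ is semiregular for every line bundle $\mathcal L$ on $Z$.*

*Proof.* We have $\mathcal Ext^j(\mathcal E,\mathcal E)=\bigwedge^jN_{Z/W}\cong\Omega_Z^j$. The local-to-global spectral sequence gives $\dim\operatorname{Ext}^2(\mathcal E,\mathcal E)\le b_2(Z)$. It thus suffices to show that the composite
$$HH^2(W)\to\operatorname{Ext}^2(\mathcal E,\mathcal E)\to HH_{-2}(W)$$
has rank at least $b_2(Z)$.

This composite is the action of Hochschild cohomology on the Chern character of $\mathcal E$. Under the modified Hochschild–Kostant–Rosenberg isomorphisms, it becomes the contraction
$$H^0(\textstyle\bigwedge^2T_W)\oplus H^1(T_W)\oplus H^2(\mathcal O_W)\to H^*(W,\mathbb C),\qquad \xi\mapsto\xi\lrcorner\, v(\mathcal E);$$
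see [BF, CRV]. The three summands change total degree by $-2$, $0$ and $2$. Also $v(\mathcal E)$ equals $[Z]$ plus terms of higher degree. The map is therefore block triangular, and its rank is at least that of $\xi\mapsto\xi\lrcorner[Z]$.

The symplectic star operator $\Omega^j_W\cong\Omega_W^{2n-j}$ exchanges contraction and wedge product up to sign, via $T_W\cong\Omega_W$. It acts by a sign on the $\omega$-primitive summand of $\Omega^n_W$. Since $\omega\cup[Z]=0$, it sends $[Z]$ to $\pm[Z]$. Hence the last rank equals the rank of
$$\cup[Z]=i_*i^*\colon H^2(W)\to H^{2n+2}(W).$$

By hard Lefschetz on $Z$, surjectivity of $i^*$ in degree $2$ implies surjectivity in degree $2n-2$. Dually, $i_*$ is injective on $H^2(Z)$. So this rank is $b_2(Z)$. ∎

In particular, the structure sheaf of the diagonal in $X\times X$ is semiregular. The kernel of an autoequivalence of $D^b(X)$ is its image under an autoequivalence of $D^b(X\times X)$. Such a kernel is therefore semiregular and has no negative self-extensions.

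**Proposition 3.2.** *Let $Y_1,Y_2$ be O'Grady tenfolds, and let $g\colon V_{Y_1}\to V_{Y_2}$ be a Hodge isometry sending an ample class $\ell$ to an ample class. Let $\mathcal E\in D^b(Y_1\times Y_2)$ be semiregular, with no negative self-extensions. Suppose that, for some $B_i\in \mathrm{NS}(Y_i)$, the map $u=\exp(B_2)\Phi^H_{\mathcal E}\exp(B_1)$ satisfies*
$$u\,\xi=(g\xi g^{-1})\,u\qquad\text{for all }\xi\in\mathfrak{so}(V_{Y_1}).$$
*Then $u$ remains algebraic on all small deformations of $(Y_1,Y_2)$ along which $\ell$ and $g$ remain Hodge.*

*Proof.* On such a deformation, the operators $p-q$ of the two factors lie in $\mathfrak{so}(V_{Y_i})_{\mathbb C}$ and are conjugate under $g$. So $u$ remains Hodge. Its class is $\exp(B_1+B_2)v(\mathcal E)$. Since Todd classes remain Hodge, so does $w=\exp(B_1+B_2)\operatorname{ch}(\mathcal E)$.

Slices of Hilbert schemes give smooth projective families over smooth varieties $\mathcal B_1,\mathcal B_2$ that are locally the universal deformations of $(Y_1,\ell)$ and $(Y_2,g\ell)$. By local Torelli, the Hodge locus of $g$ is a smooth germ in $\mathcal B_1\times\mathcal B_2$. By [CDK], it is a branch of an irreducible algebraic subvariety. Let $\mathcal B$ be the smooth locus of the normalisation of that subvariety.

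The class $w$ is Hodge on an open subset of $\mathcal B$, so all its flat continuations are Hodge. By the Hodge–Riemann relations, its monodromy orbit is finite. Perry's theorem now applies on a finite étale cover of $\mathcal B$. ∎

## 4. Hodge isometries

Say that an isometry $g\colon V_X\to V_{X'}$ is *realised* if some algebraic isomorphism $H^*(X)\to H^*(X')$ covers an isometry $\gamma$ with $\gamma|_{V_X}=g$. Realised isometries are closed under composition and change of sign.

**Proposition 4.1.** *Every Hodge isometry $V_X\to V_{X'}$ between O'Grady tenfolds is realised, and is algebraic.*

*Proof.* For $g\in O(\Lambda_{\mathbb Q})$ and a positive vector $\ell\in\Lambda_{\mathbb Q}$, consider the statement

> $\mathcal R(g,\ell)$: for every $x\in D_\ell$ and all $X,X'\in\mathfrak M$ with periods $x$ and $gx$, the isometry $g$ is realised.

By surjectivity of the period map, $\mathcal R(g,\ell)$ and $\mathcal R(g',g\ell)$ imply $\mathcal R(g'g,\ell)$. We prove $\mathcal R(g,\ell)$ for all $g$ and $\ell$.

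*Step 1: propagation.* Call $x\in D_\ell$ *generic* if $x^\perp\cap\Lambda_{\mathbb Q}=\mathbb Q\ell$. The other periods form a meagre set. For generic $x$, the pair $(X,X')$ is unique by (P2). Let $O$ be the union of all open subsets of $D_\ell$ at whose generic points $g$ is realised.

Take $x\in\overline O$ and any pair $(X,X')$ over $(x,gx)$. The Kuranishi families give a family of such pairs over a ball $U\subset D_\ell$ around $x$. There are only countably many rational maps $H^*(X)\to H^*(X')$. So one of them realises $g$, after parallel transport, on a non-meagre subset of $U$. By (P3), it does so on all of $U$.

Thus $g$ is realised for $(X,X')$, and $U\subset O$. In particular $O$ is closed. Hence $\mathcal R(g,\ell)$ holds as soon as $O$ meets both components of $D_\ell$.

*Step 2: good reflections.* Let $h\in\Lambda_{\mathbb Q}$ be negative, with reflection $r_h$. The plane $N=\langle\ell,h\rangle$ has signature $(1,1)$, and the segment $I=[\ell,r_h\ell]$ consists of positive vectors. Call $(\ell,h)$ *good* if no short vector in $N$ is orthogonal to a point of $I$. We prove $\mathcal R(r_h,\ell)$ in this case.

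In either component of $D_\ell$, choose $x_0\in D_N$ with $x_0^\perp\cap\Lambda_{\mathbb Q}=N$. By goodness and (P1), for $x\in D_N$ near $x_0$, no short vector of $x^\perp$ is orthogonal to a point of $I$. Lemma 2.2 and (P2) give an admissible $X$ with such a period on which $\ell$ and $r_h\ell$ are both ample, after possibly replacing $\ell$ by $-\ell$. Note that $h\in\mathrm{NS}(X)$.

Take $\Phi\colon D^b(X)\to D^b(Y)$ as in (3), and a line bundle $\mathcal L$ on $Y$ whose class is a nonzero multiple of $\gamma_0h$. Put $\Theta=\Phi^{-1}\circ(\otimes\mathcal L)\circ\Phi$. Then $\Theta^H$ covers $\exp(-B)\,\theta\exp(B)$, where $\theta=\gamma_0^{-1}\exp(c_1(\mathcal L))\gamma_0$. For some nonzero rational multiple $k$ of $h$,
$$\theta\alpha=\alpha,\qquad\theta\mu=\mu+(\mu,k)\alpha\quad(\mu\in V),\qquad\theta\beta=\beta+k+\tfrac12q(k)\alpha .$$

Put $c=-2/q(k)$ and $\gamma=\exp(ck)\,\theta\exp(ck)$. This isometry fixes $k^\perp\cap V$ pointwise. On $k$, its three factors act successively by
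$$k\mapsto k-2\beta\mapsto-k-2\beta\mapsto-k.$$
So $\gamma|_V=r_h$. Moreover $\gamma$ is covered by $\exp(ck+B)\,\Theta^H\exp(ck-B)$.

Apply Proposition 3.2 to the kernel of $\Theta$, with $g=r_h$. It shows that $O$ contains a neighbourhood of the period of $X$. Step 1 gives $\mathcal R(r_h,\ell)$.

*Step 3: all negative reflections.* Let $\ell$ be positive and $h$ negative. For any negative rational $k$, we have $r_h=r_k\,r_{r_kh}\,r_k$. It suffices to choose $k$ so that the three pairs
$$(\ell,k),\qquad(r_k\ell,r_kh),\qquad(r_kr_h\ell,k)$$
are good.

Let $k$ range over a compact ball of negative real vectors. The associated planes and segments then range over compact families. A short vector lying in such a plane and orthogonal to a point of the segment is bounded. So only finitely many short vectors $\delta$ can violate goodness.

For a given $\delta$, a violation requires $\delta\in\langle\ell,k\rangle$, or $r_k\delta\in\langle\ell,h\rangle$, or $\delta\in\langle r_h\ell,k\rangle$. These conditions force
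$$k\in\langle\ell,h,\delta\rangle\cup\delta^\perp .$$
Choose a rational $k$ in the ball outside these finitely many proper subspaces.

*Step 4: generation.* The negative reflections generate a normal subgroup of $O(\Lambda_{\mathbb Q})$. Since $\Lambda_{\mathbb Q}$ is isotropic of dimension at least $5$, its spinorial kernel is perfect and simple modulo its centre [Ar, Chapter V]. So our subgroup contains the spinorial kernel.

Under the map (determinant, spinor norm), the negative reflections give all pairs $(-1,a)$ with $a<0$. These generate a subgroup of index two in $\{\pm1\}\times\mathbb Q^*/\mathbb Q^{*2}$. The element $-\mathrm{id}$ maps to $(1,-3)$, which lies outside it. Hence the negative reflections and $-\mathrm{id}$ generate $O(\Lambda_{\mathbb Q})$. This proves that every Hodge isometry is realised.

*Step 5: degree two.* Let $\Psi$ realise $g$, covering $\gamma$. Then $\gamma$ either preserves or exchanges the lines $\mathbb Q\alpha$ and $\mathbb Q\beta$. In the first case, $\Psi|_{H^2}$ is a nonzero multiple of $g$. In the second, $\Psi$ sends $\alpha^4\lambda$ to a fixed nonzero multiple of $\beta^4g(\lambda)$. Composing with the algebraic map $H^{18}(X')\to H^2(X')$ of §2.2 again gives a nonzero multiple of $g$. ∎

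## 5. A cycle linking the two summands

### 5.1. The most singular stratum

Let $(S,H)$ be a polarised K3 surface, with $H$ generic for the Mukai vector $\mathbf v=(2,0,-2)$. Let $\pi\colon X\to M=M_{\mathbf v}(S,H)$ be O'Grady's resolution [OG], and let $\sigma$ be the class of its reduced exceptional divisor. By [R, PR], $q(\sigma)=-6$, and
$$V_0:=\sigma^\perp\cap V=\pi^*H^2(M)$$
is isometric to $\mathbf v^\perp$ through the Mukai homomorphism. It has dimension $23$.

The sheaves $\mathcal I_\zeta\oplus\mathcal I_\zeta$, for $\zeta\in F:=S^{[2]}$, form the most singular stratum $F\subset M$. The Mukai homomorphism of $M$ restricts on $F$ to twice that of $F$, since the family is a sum of two copies of the universal ideal sheaf [OPR, §1]. Thus restriction $V_0\to H^2(F)$ is twice an isometry. The Fujiki constant of $F$ is $3$, so
$$\int_Fy^4=48\,q(y)^2\qquad(y\in V_0).\tag{4}$$

Let $\mathrm{LG}\subset\mathbb P^4$ be the Grassmannian of Lagrangian planes in $\mathbb C^4$. It is a smooth quadric threefold. If $\mathcal U$ is its tautological bundle, then $T^*\mathrm{LG}=\operatorname{Sym}^2\mathcal U$. Lehn and Sorger [LS] show that, analytically near each point of $F$, the map $\pi$ is
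$$\mathbb C^4\times T^*\mathrm{LG}\longrightarrow\mathbb C^4\times\{a\in\mathfrak{sp}_4:a^2=0\},$$
with $F$ corresponding to $\mathbb C^4\times\{0\}$.

Consequently $P=\pi^{-1}(F)_{\rm red}$ is smooth of dimension $7$, and $p\colon P\to F$ is a bundle with fibre $\mathrm{LG}$. The normal bundle of the inclusion $j\colon P\hookrightarrow X$ restricts to $T^*\mathrm{LG}$ on each fibre.

In the local model, the exceptional divisor is the zero locus of $\det\colon\operatorname{Sym}^2\mathcal U\to(\det\mathcal U)^{2}=\mathcal O(-2)$. Since $\mathrm{LG}$ has degree $2$ and Euler characteristic $4$, we obtain
$$\int_{\mathrm{LG}}\sigma^3=-16,\qquad\int_{\mathrm{LG}}c_3(N_{P/X})=-4.\tag{5}$$

Define
$$Z=P\times_FP\subset X\times X .$$
It is smooth and connected of dimension $10$. Its class acts on $H^*(X)$ by $u=j_*p^*p_*j^*$.

By Leray–Hirsch, $H^2(P)=H^2(F)\oplus\mathbb Q\sigma$ and $H^2(Z)=H^2(F)\oplus\mathbb Q\sigma_1\oplus\mathbb Q\sigma_2$, where subscripts denote pullback from the two factors. So $H^2(X)\to H^2(P)$ and $H^2(X\times X)\to H^2(Z)$ are surjective. The symplectic form $\omega$ of $X$ restricts on $P$ to a pullback from $F$. Hence $Z$ is Lagrangian for $\omega_1-\omega_2$, and Lemma 3.1 applies to it.

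**Proposition 5.1.** *Let $\widetilde V_0$ be the orthogonal complement of $\sigma$ in $\widetilde V$. Then $u$ commutes with $\mathfrak{so}(\widetilde V_0)$, and $u(A)\not\subset A$.*

*Proof.* The map $u$ preserves degrees. By the projection formula, it commutes with $e_y$ for all $y\in V_0$. If $q(y)\ne0$, then $u$ is a vector of weight zero killed by $e_y$ in the $\mathfrak{sl}_2$-module $\operatorname{End}H^*(X)$. So it also commutes with $f_y$. These operators generate $\mathfrak{so}(\widetilde V_0)$, which proves the first claim.

By (5), $u(\sigma^3)=-16[P]$. Thus $[P]$ is $\mathfrak{so}(V_0)$-invariant, and it suffices to show that $[P]\notin A$.

Suppose otherwise. The degree-six part of $A$ is $\operatorname{Sym}^3V$, so invariance gives
$$[P]=a\,\sigma^3+b\,\sigma q_0\qquad(a,b\in\mathbb Q),$$
where $q_0\in\operatorname{Sym}^2V_0$ is dual to $q|_{V_0}$.

Fix $y\in V_0$ with $n=q(y)\ne0$. In (1), the pairings of the factors of $q_0y^{2m}$ contribute $(23+2m)(2m-1)!!\,n^m$. Hence
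$$\int\sigma^4y^6=108\cdot15n^3,\qquad\int\sigma^2q_0y^6=-174\cdot15n^3,$$
$$\int\sigma^6y^4=-3240\cdot3n^2,\qquad\int\sigma^4q_0y^4=2916\cdot3n^2 .$$

On the other hand, $\int_P\sigma y^6=0$, because $y|_P$ comes from the fourfold $F$. By (4) and (5), $\int_P\sigma^3y^4=-16\cdot48n^2$. Therefore
$$108a-174b=0,\qquad3240a-2916b=256 .$$
The solution is $a=29/162$, $b=1/9$.

Now compute $\int_X[P]^2y^4$ in two ways. The self-intersection formula and (5) give $-4\int_Fy^4$. Since $q_0y^4$ restricts to zero on $P$, the expression for $[P]$ gives $-16a\int_Fy^4$. Thus $a=1/4$, a contradiction. ∎

### 5.2. Transport to every O'Grady tenfold

**Theorem 5.2.** *Every O'Grady tenfold $X'$ has an algebraic endomorphism of $H^*(X')$ that commutes with $\mathfrak{so}(V_{X'})$ and does not preserve $A$.*

*Proof.* Let $\ell'$ be an integral ample class on $X'$, with $q(\ell')=2d$.

*Step 1: an admissible moduli space.* Start with a polarised K3 surface of degree $2d$ and Picard rank one. The polarisation stays $\mathbf v$-generic under small deformations, and the resolved moduli spaces form a smooth family [PR]. By [R], their periods fill an open subset of $D_N$, where $N\cong\langle2d\rangle\oplus A_2(-1)$. By Lemma 2.2, one of them, say $X$, is admissible. Fix $\Phi\colon D^b(X)\to D^b(Y)$ as in (3).

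*Step 2: a semiregular kernel.* Let $i\colon Z\hookrightarrow X\times X$ be the inclusion, and put
$$\mathcal K=i_*\mathrm{pr}_1^*\omega_{P/F},\qquad\kappa=c_1(\omega_{P/F}).$$
The sheaf $\mathcal K$ is semiregular by Lemma 3.1.

Since the normal bundle of $Z$ is $\Omega_Z$, Grothendieck–Riemann–Roch gives $v(i_*\mathcal L)=i_*\exp\big(c_1(\mathcal L)+\tfrac12c_1(Z)\big)$ for any line bundle $\mathcal L$. Here $c_1(Z)=-\kappa_1-\kappa_2$, so
$$v(\mathcal K)=i_*\exp\big(\tfrac12(\kappa_1-\kappa_2)\big).$$
The map $H^2(X)\to H^2(P)$ is a surjection of polarisable Hodge structures. So some $D\in \mathrm{NS}(X)$ restricts to $\kappa/2$, and
$$\Phi^H_{\mathcal K}=\exp(-D)\,u\exp(D).$$

*Step 3: moving $\sigma$ into the plane $\langle\alpha,\beta\rangle$.* For $m\in\mathbb Z$, put $\Phi_m=\Phi\circ(\otimes\mathcal O(m\sigma))$. Let $\mathcal E$ be the kernel of $\Phi_m\Phi_{\mathcal K}\Phi_m^{-1}$. It is the image of $\mathcal K$ under an equivalence $D^b(X\times X)\cong D^b(Y\times Y)$. So it is semiregular and has no negative self-extensions. Its action is
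$$\Phi_{\mathcal E}^H=\Psi u\Psi^{-1},\qquad\Psi=\Phi^H\exp(m\sigma-D).$$

The map $\Psi$ covers $\widetilde\Phi\exp(m\sigma-D)$. By Proposition 5.1, $\Phi^H_{\mathcal E}$ does not preserve $A$, and it commutes with $\mathfrak{so}(w^\perp)$, where
$$w=\widetilde\Phi\exp(m\sigma-D)\sigma=\widetilde\Phi\sigma-\big(6m+(D,\sigma)\big)\widetilde\Phi\beta\ \in\widetilde V_Y .$$

Since $(\widetilde\Phi\beta,\beta)\ne0$, we can choose $m$ with $(w,\beta)\ne0$. Then $w=r\alpha+\lambda+s\beta$ with $r\ne0$ and $\lambda\in \mathrm{NS}(Y)$. The vector $\exp(-\lambda/r)w$ lies in $\langle\alpha,\beta\rangle$, so its orthogonal complement contains $V_Y$. Therefore
$$u'=\exp(-\lambda/r)\,\Phi^H_{\mathcal E}\exp(\lambda/r)$$
commutes with all of $\mathfrak{so}(V_Y)$ and does not preserve $A$.

By Proposition 3.2 with $g=\mathrm{id}$, the map $u'$ remains algebraic on all small deformations of $(Y,\ell)$, for any ample class $\ell$.

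*Step 4: reaching $X'$.* The quadratic space $\mathrm{NS}(Y)\cong \mathrm{NS}(X)$ represents $2d$. So rational points are dense in the real quadric $q=2d$, and we can choose $\ell$ rational and ample with $q(\ell)=2d$.

Witt's theorem gives an isometry $g\colon V_{X'}\to V_Y$ with $g\ell'=\ell$. The rational orthogonal group of $\ell^\perp$ is dense in the real one, which acts transitively on $D_\ell$. We may therefore assume that $g$ sends the period of $X'$ arbitrarily close to that of $Y$.

Then $g$ is a Hodge isometry from $X'$ to a small deformation $Y_t$ of $(Y,\ell)$. By Proposition 4.1, it is realised by an algebraic isomorphism $\Psi'$. The inverse of $\Psi'$ is algebraic too, since both varieties satisfy the standard conjectures. The endomorphism $\Psi'^{-1}u'_t\Psi'$ has the required properties. ∎

## 6. Proofs of the main results

For an isometry $g$ of second cohomology groups, let $\tilde g$ be its extension fixing $\alpha$ and $\beta$.

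**Proof of Theorem C.** Let $t\in\mathsf G(\mathbb C)$, and put $g=t|_{V_{\mathbb C}}$. By Lemma 2.1, $t$ is a graded ring automorphism and $g$ is an isometry. So $t$ conjugates $e_\lambda,f_\lambda$ to $e_{g\lambda},f_{g\lambda}$, and hence covers $\tilde g$. By Schur's lemma,
$$t|_A=c_A\,\mathbb S(\tilde g)|_A,\qquad t|_R=c_R\,\mathbb S(\tilde g)|_R$$
for scalars $c_A,c_R$. Since $t(1)=1$, we have $c_A=1$.

Let $\nu\colon A\to R$ be the corresponding block of the endomorphism in Theorem 5.2. It is nonzero, commutes with $t$, and is $SO(V)$-invariant.

As a representation of $O(V)$, the space $\operatorname{Hom}(A,R)$ embeds in $\widetilde V^{\otimes9}$. This is a sum of powers $V^{\otimes k}$ with $k\le9<\dim V$. By the first fundamental theorem of invariant theory, its $SO(V)$-invariants are $O(V)$-invariant. So $\nu$ also commutes with $\mathbb S(\tilde g)$, which forces $c_R=c_A=1$. We have shown that
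$$t=\mathbb S(\tilde g)\qquad\text{for all }t\in\mathsf G(\mathbb C).\tag{6}$$

The form on $\widetilde V$ is $\mathsf G$-invariant. So the projectors onto traceless tensors are algebraic, and the motives in Theorem C are defined. By (6), the isomorphism $\tau$ of (2) is $\mathsf G$-equivariant. Hence $\tau$ and $\tau^{-1}$ are algebraic. Finally, $\tau$ commutes with the grading operator in $\mathfrak{so}(\widetilde V)$, which gives the stated Tate twist. ∎

**Proof of Theorem B.** The isometry $g$ is algebraic by Proposition 4.1. The monodromy group contains reflections [On]. So there is a parallel transport operator $\eta\colon H^*(X)\to H^*(X')$ such that $g_0=\eta^{-1}g$ lies in $SO(V_X)$.

Since $\mathfrak{so}(V_X)$ acts by derivations, $\eta\circ\mathbb S(\tilde g_0)$ is a graded ring isomorphism extending $g$. It covers $\tilde g$, so it is a rational multiple of $\mathbb S(\tilde g)$ on each of $A$ and $R$. It is algebraic because $g$ and the isomorphisms $\tau^{\pm1}$ are. ∎

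**Proof of Theorem A.** Write $T=T(X)$. The group $\mathsf G$ fixes $\mathrm{NS}(X)$. By (6), it is a subgroup of $O(T)$ acting on $H^*(X)$ through $\mathbb S$. It contains the Hodge group, whose invariants in $H^*(X^k)$ are the Hodge classes.

Let $\mathsf C$ be the centraliser of $K$ in $O(T)$. By Zarhin [Z], the Hodge group is the identity component $\mathsf C^\circ$. If all elements of $K$ are algebraic, then
$$\mathsf C^\circ\subset\mathsf G\subset\mathsf C.\tag{7}$$

*The CM case.* The field $K$ is generated by a Hodge isometry of $T$ [H1, Chapter 3, Theorem 3.7]. Extended by the identity on $\mathrm{NS}(X)$, this isometry is algebraic by Theorem B. So (7) holds. The group $\mathsf C$ is a unitary group and is connected. Hence $\mathsf G=\mathsf C^\circ$, and Lemma 2.1 gives the Hodge conjecture for all powers of $X$.

*The totally real case.* Here $m=\dim_KT$ is at least $3$ [vG, Lemma 3.2]. The space $T_{\mathbb C}$ is an orthogonal sum of $K$-eigenspaces $T_i$ of dimension $m$, and $\mathsf C_{\mathbb C}=\prod_iO(T_i)$.

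Assume that all elements of $K$ are algebraic, as is automatic when $K=\mathbb Q$. The partitions $(5)$ and $(2,2)$ have at most two rows. So $H^*(X)$ embeds equivariantly in $\operatorname{Sym}^\bullet(\widetilde V^{\oplus2})$, and $H^*(X^k)$ embeds in $\operatorname{Sym}^\bullet(\widetilde V^{\oplus2k})$.

An $SO_m$-invariant polynomial in fewer than $m$ vectors is $O_m$-invariant. Thus, when $2k<m$, every Hodge class on $X^k$ is $\mathsf C$-invariant. By (7) and Lemma 2.1, it is algebraic. Since $m\geq3$, this always applies to $k=1$.

Conversely, suppose the Hodge conjecture holds for $H^4(X)$. Each element of $K$ is self-adjoint, so it defines a Hodge class in $\operatorname{Sym}^2T\subset H^4(X)$. This class is fixed by $\mathsf G$. The endomorphism therefore commutes with $\mathsf G$ and is algebraic. This proves parts 2 and 3, and the first sentence of part 1.

Finally, real multiplication requires $24-\rho=[K:\mathbb Q]\,m$ with $[K:\mathbb Q]\ge2$ and $m\ge3$. This excludes the listed Picard ranks. It also gives $m\le11$, so the corresponding period domains have dimension $m-2\le9$, as claimed in the introduction. ∎

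**Proof of Corollary D.** If $\rho\ge5$, then $T(X)$ has signature $(2,s)$ with $s\le17$. By Hasse–Minkowski it embeds in the rational K3 lattice, since the codimension is at least three.

Given an embedding, surjectivity of the K3 period map provides a projective K3 surface $S$ with a Hodge isometry $T(S)\cong T(X)$. Let $X_S$ be O'Grady's resolved moduli space on $S$, for a generic polarisation. By Witt's theorem, $T(X)\cong T(S)\cong T(X_S)$ extends to a Hodge isometry $V_X\cong V_{X_S}$. Theorem B gives $\mathfrak h(X)\cong\mathfrak h(X_S)$ as algebras.

The Mukai isomorphism $T(S)\to T(X_S)$ is algebraic. To see this, extend the Chern character of a quasi-universal family from the stable locus to $S\times X_S$. The resulting error takes values in $\mathbb Q\sigma$, so it vanishes on $T(S)$. The inverse is algebraic by the standard conjectures for $S$ and $X_S$.

Hence the elements of $K$ are algebraic on $X$ if and only if they are algebraic on $S$. The latter condition is the Hodge conjecture for $S\times S$. Part 3 of Theorem A completes the proof. ∎
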